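# Spectral decomposition of multi-singular hyperbolic flows in every $C^r$ topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pacifico, Yang and Yang proved an ergodic substitute, in the $C^1$ topology, for the Spectral Decomposition Conjecture for singular star flows. We prove the spectral decomposition itself, in every dimension and every $C^r$ topology, $1\le r\le\infty$. A generic multi-singular hyperbolic vector field has finitely many chain recurrence classes, and each is a singularity or an isolated homoclinic class. The new tools are a lower bound for the entropy of separatrix closures and a $C^\infty$ connecting lemma for pseudo-orbits.

## 1. Introduction

Let $M$ be a closed Riemannian manifold. A *class* means a chain recurrence class. It is *trivial* if it is one singularity or one periodic orbit. A vector field is *star* if all singularities and periodic orbits of all $C^1$-nearby fields are hyperbolic.

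The Spectral Decomposition Conjecture ([ZGW], [PYY2, Conjecture 1]) says that a generic star field has finitely many classes, and that the non-trivial ones are homoclinic classes.

Let $\mathcal M^r$ be the set of multi-singular hyperbolic $C^r$ vector fields (see §2), with the $C^r$ topology. By [BdL, CLYZ], $\mathcal M^1$ is an open and dense subset of the star fields.

### Previous results

The conjecture holds for non-singular flows (Gan–Wen [GW]) and $C^1$-generically in dimension three (Morales–Pacifico [MP]; see also [CY]). In arbitrary dimension, the best results I know are the following. All concern the $C^1$ topology.

* For generic star fields, a class of positive entropy is an isolated homoclinic class. A non-trivial class of zero entropy is sectional-hyperbolic for $X$ or $-X$ and has no periodic orbit [PYY1].
* Open and densely, a star field of positive entropy has a unique measure of maximal entropy. For each fixed $h>0$, open and densely, only finitely many classes have entropy above $h$, and each has a unique measure of maximal entropy [PYY2, Theorems A, B]. Further ergodic results appear in [LL, PYYZ].
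* A preprint of Rego and Vivas [RV] states that a generic non-trivial sectional-hyperbolic class is a homoclinic loop, a union of saddle connections, or robustly a homoclinic class. Combined with [PYY1] and the Kupka–Smale theorem, this statement would give the generic conjecture for $r=1$.

This theory depends on $C^1$ perturbation lemmas such as [BC], whose $C^r$ versions are open in general. A $C^r$ connecting lemma is known for three-dimensional Lorenz attractors [STW].

### New results

**Theorem 1 (spectral decomposition).** *Let $1\le r\le\infty$.*

*(a) A generic $X\in\mathcal M^r$ has finitely many classes. Each non-trivial class is an isolated homoclinic class, and all its periodic orbits are homoclinically related.*

*(b) On an open and dense subset of $\mathcal M^r$, the number of classes is finite and locally constant, and every non-trivial class contains a horseshoe.*

The singularities of a non-trivial class $C$ split into a set $S_+$ of Lorenz type and a set $S_-$ of reverse Lorenz type. In §2 we define these sets and an explicit hyperbolicity rate $\chi(C)>0$.

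**Theorem 2 (entropy gap).** *Let $1\le r\le\infty$, let $X\in\mathcal M^r$ be generic, and let $C$ be a non-trivial class. Let $z\in C$ be a regular point of $W^u(\sigma)$ with $\sigma\in S_+$, or of $W^s(\sigma)$ with $\sigma\in S_-$. Then*
$$h_{\rm top}\big(\overline{\operatorname{Orb}(z)}\big)\ge\chi(C).$$
*In particular, $h_{\rm top}(C)\ge\chi(C)$ if $C$ contains a singularity.*

**Theorem 3 ($C^\infty$ connecting lemma).** *Let $X\in\mathcal M^\infty$ be Kupka–Smale with $C^\infty$-linearizable singularities, and let $C$ be a non-trivial class. Each of the following can be achieved by an arbitrarily $C^\infty$-small perturbation:*

*(i) a periodic orbit through a given neighborhood of a given regular point $p\in C$;*

*(ii) a transverse intersection of $W^u(\gamma)$ and $W^s(\gamma')$, for given distinct periodic orbits $\gamma,\gamma'\subset C$.*

**Corollary 4.** *(a) Let $1\le r\le\infty$ and let $X\in\mathcal M^r$ be generic. Every non-trivial class $C$ has a unique equilibrium state for every Hölder potential $\phi$ such that $\phi(\sigma)<P(\phi,X|_C)$ at all singularities $\sigma\in C$. If $h_{\rm top}(X)>0$, then $X$ has a unique measure of maximal entropy.*

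*(b) On a $C^1$ open and dense set of star fields there are finitely many classes, and each has exactly one measure of maximal entropy.*

Part (a) is a $C^r$-generic version of [PYY2, Theorem A]. Part (b) removes the threshold $h$ from [PYY2, Theorem B].

Theorem 1 and Corollary 4(a) are new for $2\le r\le\infty$. Theorem 2 is new for every $r$, and so is Theorem 3 in this generality. For $r=1$, Theorem 1 proves the generic conjecture independently of [RV], [PYY1] and the $C^1$ connecting lemma.

For $r\ge2$, I do not claim that $\mathcal M^r$ is $C^r$-dense among star fields. The equality of classes with homoclinic classes is proved generically, not on an open set.

Several ideas come from elsewhere. Rescaled Poincaré maps are due to Liao, and our compactification is a variant of the one in [LGW]. The dimension count in §3 is in the spirit of Palis–Takens [PT]. Section 4 is a non-generic version of the isolation argument in [PYY1]. Section 5 uses Shilnikov's cross form of the passage near a saddle.

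## 2. Preliminaries

### 2.1 Definitions

Write $x_t=f_t(x)$ for the flow and $m(\cdot)$ for the conorm. At a regular point let $N_x=X(x)^\perp$, with orthogonal projection $\pi$. Put
$$\psi_t=\pi\circ Df_t|_{N_x},\qquad \psi_t^*=\frac{|X(x)|}{|X(x_t)|}\,\psi_t .$$

A hyperbolic singularity $\sigma$ of a compact invariant set $\Lambda$ is *active* if $\Lambda$ contains regular points of both $W^s(\sigma)$ and $W^u(\sigma)$. This is automatic if $\Lambda\neq\{\sigma\}$ is chain transitive. We only need the definition from [CLYZ] for sets whose singularities are all active. Such a set is *multi-singular hyperbolic* if the following hold.

* **(M1)** Over its regular points there is a dominated splitting $N=E\oplus F$ for $\psi_t$, with constant dimensions.
* **(M2)** There are $\eta,T>0$ and a compact isolating neighborhood $V$ of its singularities such that $\|\psi_t|_{E(x)}\|\le e^{-\eta t}$ and $m(\psi_t|_{F(x)})\ge e^{\eta t}$ whenever $x,x_t\in\Lambda\setminus V$ and $t\ge T$.
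* **(M3)** At each singularity, $A=DX(\sigma)$ preserves a splitting $E^{ss}\oplus E^c\oplus E^{uu}$ of dimensions $\dim E$, $1$, $\dim F$. The top exponent $\lambda^{ss}$ on $E^{ss}$, the exponent $\lambda^c$ on $E^c$ and the bottom exponent $\lambda^{uu}$ on $E^{uu}$ satisfy
$$0<|\lambda^c|<\min(-\lambda^{ss},\lambda^{uu}).$$
If $\lambda^c<0$, then $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$, and we write $\sigma\in S_+$. If $\lambda^c>0$, then $W^{uu}(\sigma)\cap\Lambda=\{\sigma\}$, and we write $\sigma\in S_-$.

A field is multi-singular hyperbolic if each class is a hyperbolic singularity or a multi-singular hyperbolic set. Compact invariant sets in a small neighborhood of such a set are again multi-singular hyperbolic [CLYZ, Theorem B]. Those without singularities are uniformly hyperbolic. Replacing $X$ by $-X$ exchanges $E$ with $F$ and $S_+$ with $S_-$.

An ergodic measure is *regular* if it is not a Dirac mass at a singularity. Define $\chi(\Lambda)$ as the infimum of:

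* the numbers $\min(-\lambda^{ss},\lambda^{uu})-|\lambda^c|$ at the singularities of $\Lambda$;
* the absolute values of the Lyapunov exponents of $\psi_t$ for regular ergodic measures on $\Lambda$.

A regular ergodic measure gives positive mass to $\Lambda\setminus V$. By (M2) and recurrence, its exponents are at most $-\eta$ on $E$ and at least $\eta$ on $F$. Hence $\chi(\Lambda)>0$.

### 2.2 A compactification

The tangent flow induces a continuous flow on the compact manifold
$$\mathbb H=(TM\setminus 0)/(v\sim2v).$$
Identify a regular point $x$ with its *lift* $[X(x)]$. The bundle $N$ and the cocycles extend continuously to $\mathbb H$, by $N_{[v]}=v^\perp$, $\psi_t=\pi\circ Df_t$ and $\psi_t^*=(|v|/|Df_tv|)\psi_t$. For a compact invariant set $L$, let $\hat L\subset\mathbb H$ be the closure of its regular part.

Let $\Lambda$ be multi-singular hyperbolic. Choose continuous functions $w_\pm$ on $M$, positive outside $S_\pm$, equal to $|X|$ near $S_\pm$ and equal to $1$ near $S_\mp$. The ratio $w_\pm(x_t)/w_\pm(x)$ extends continuously to $\hat\Lambda$. It equals $|Df_tv|/|v|$ over $S_\pm$ and $1$ over $S_\mp$.

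**Lemma 2.1.** *The splitting $E\oplus F$ extends continuously to $\hat\Lambda$. The following statements and their time reversals hold.*

*(a) If $[v]\in\hat\Lambda$ lies over $\sigma\in S_+$, then $v\in E^{cu}:=E^c\oplus E^{uu}$, $E=\pi(E^{ss})$ and $F=\pi(E^{cu})$.*

*(b) Let $\sigma\in S_+$ and let $x\in\Lambda$ be regular. If $x\in W^u(\sigma)$, then $E(x)\cap T_xW^u(\sigma)=0$. If $x\in W^s(\sigma)$, then $F(x)\cap T_xW^s(\sigma)=0$.*

*(c) For $0<\lambda<\chi(\Lambda)$ there is $K$ such that, for all regular $x\in\Lambda$ and $t\ge0$,*
$$m(\psi_t^*|_{F(x)})\ge K^{-1}e^{\lambda t}\frac{w_+(x)^2}{w_+(x_t)^2},\qquad \|\psi_t^*|_{E(x)}\|\le Ke^{-\lambda t}\frac{w_-(x)^2}{w_-(x_t)^2}.$$

*Proof.* A dominated splitting of a continuous cocycle extends to the closure of its domain, and it is unique once the dimensions are fixed.

(a) This argument follows [LGW]. Suppose $v\notin E^{cu}$. In a chart, $X(x)=Ax+o(|x|)$, so there are regular points $x^n\to\sigma$ of $\Lambda$ in a fixed cone $\{|x^{cu}|\le K|x^{ss}|\}$. In adapted norms and in a small ball, this cone is backward invariant, and $|x^{ss}|$ grows backward in it. The backward orbits of the $x^n$ therefore leave the ball, after times tending to infinity. A limit of the exit points has its forward orbit in the cone and the ball. So it lies in $W^{ss}(\sigma)\cap\Lambda$, contradicting (M3).

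Finally, $\pi(E^{ss})\oplus\pi(E^{cu})$ is an invariant dominated splitting over the directions in $E^{cu}$. By uniqueness it equals $E\oplus F$.

(b) Both intersections are $\psi_t$-invariant, so we may pass to a limit at $\sigma$. In the first case a limit direction $v$ lies in $E^{uu}$, and $\pi(E^{ss})\cap E^{uu}=0$. In the second case $v\in E^c$, and $\pi(E^{cu})\cap(E^{ss}\oplus E^c)=0$.

(c) Consider the continuous cocycle $\Psi_t=(w_+(x_t)/w_+(x))^2\,\psi^*_t|_F$ on $\hat\Lambda$. The uniform growth rate of a continuous subadditive cocycle on a compact space is the supremum of its rates over ergodic measures [Sch]. Applying this to $\log\|\Psi_t^{-1}\|$, it suffices to show that every exponent of $\Psi$, for every ergodic measure, is at least $\chi(\Lambda)$.

* Over a regular measure, recurrence shows that the scalar factors do not change the exponents of $\psi|_F$.
* Over $\sigma\in S_+$, we have $|\Psi_tv'|=|e^{tA}v\wedge e^{tA}v'|/|v|$ with $v,v'\in E^{cu}$. The exponents are at least $\lambda^{uu}+\lambda^c$.
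* Over $\sigma\in S_-$, we have $\Psi=\psi^*$, $v\in E^{ss}\oplus E^c$ and $F=\pi(E^{uu})$. The exponents are at least $\lambda^{uu}-\lambda^c$.

This proves the first inequality. The second is its time reversal. ∎

**Lemma 2.2.** *For compact invariant $L\subset\Lambda$, we have $h_{\rm top}(\hat L)\le h_{\rm top}(L)$.*

*Proof.* We use the variational principle. If an ergodic measure on $\hat L$ projects to a regular measure, the projection is an isomorphism.

Otherwise the measure is invariant under $e^{tA}$ on the fiber over a singularity. Let $V_\mu$ be the span of the real and imaginary parts of the eigenvectors of $A$ whose eigenvalues have real part $\mu$. By the Jordan form, the direction of $e^{tA}v$ approaches some $V_\mu$. By recurrence, the measure lives on one $V_\mu$. There $e^{tA}$ is conformal for a suitable inner product, so it acts by isometries of the metric $|dv|/|v|$. The entropy is then zero. ∎

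### 2.3 Rescaled Poincaré maps

For regular $x$, parametrize the normal disc by $\iota_x(v)=\exp_x(|X(x)|v)$, $v\in N_x$. The following holds for any $C^1$ field ([GY, Lemmas 2.2–2.4], [WW, Proposition 2.2]).

**(P)** For small $\rho$, a point within $\rho|X(x)|$ of $x$ flows in time $O(\rho)$ to a unique point $\iota_x(v)$ with $|v|=O(\rho)$. For fixed $T$, the holonomy $P_x$ from the disc at $x$ to the disc at $x_T$, read in these coordinates, is defined on a ball of fixed radius. Moreover $DP_x(v)\to\psi_T^*$ as $v\to0$. All of this is uniform in $x$.

**Lemma 2.3.** *There is $T>0$ such that for every small $\alpha>0$ there is $\rho>0$ with the following property. Suppose $x\in\Lambda$ is regular and*
$$w_+(x)^2/w_+(x_{-kT})^2\le 2^kD\qquad\text{for all }k\ge0 .$$
*Then there is an $\alpha$-Lipschitz graph through $0$, over the ball of radius $\rho/D$ in $F(x)$, whose image under $\iota_x$ consists of points backward asymptotic to the orbit of $x$.*

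We call this image an *unstable disc*. Time reversal gives stable discs.

*Proof.* Choose $T$ so that domination holds with ratio $1/4$ and, by Lemma 2.1(c),
$$\|\psi^*_{-T}|_{F(y)}\|\le\tfrac18\,w_+(y)^2/w_+(y_{-T})^2 .$$
By (P), each $P_y$ agrees on a uniform ball with a globally defined map that is Lipschitz-close to $\psi_T^*$. By domination, the graph transform preserves $\alpha$-Lipschitz graphs over $F$ through $0$. Taking limits of the images of $F(x_{-nT})$ gives an invariant sequence of such graphs at the points $x_{-kT}$.

On these graphs, one backward step multiplies norms by at most $2\|\psi^*_{-T}|_F\|$. So $k$ steps multiply norms by at most $4^{-k}2^kD=2^{-k}D$. Points of norm $O(\rho/D)$ therefore stay in the uniform balls and tend to $0$. ∎

## 3. Proof of Theorem 2

We push $W^u(\sigma)$ sideways with a parameter $a$. An itinerary of length $t$ will determine $a$ up to $O(e^{-\lambda t})$. A set of entropy less than $\lambda$ has too few itineraries to account for a whole interval of parameters.

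**The residual set.** Fix countable bases of $M$ and $\mathbb H$. Let $V,B\subset M$ and $Q\subset\mathbb H$ range over finite unions of closures of basic sets. Let $\mathcal F(V,B,Q)$ be the set of $Y\in\mathcal M^r$ satisfying one of these conditions:

* $Y$ vanishes somewhere in $B$;
* some $x\in B$ has its backward $Y$-orbit in $V$ and its lifted forward $Y$-orbit in $Q$.

This set is closed, so its boundary is nowhere dense. Take $X$ such that neither $X$ nor $-X$ lies on any of these countably many boundaries.

By symmetry we may assume $z\in W^u(\sigma)$ with $\sigma\in S_+$. Put $L=\overline{\operatorname{Orb}(z)}$, and suppose for a contradiction that
$$h_{\rm top}(L)<h<\lambda<\chi(C).$$

**Step 1: the perturbation.** Choose a neighborhood $V$ of $\sigma$ that misses some point of the orbit of $z$. Take it so small that every point with backward orbit in $V$ lies in the interior of a fixed local unstable manifold $W$. Moving $z$ along its orbit, assume that its backward orbit lies in $V$. Fix $t_0>0$ with $z_{t_0}\notin V$.

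Extend $E\oplus F$ continuously to a neighborhood of $\hat L$, and write $v=v^E+v^F$. By Lemma 2.1(c), fix $T>t_0$ so that on $\hat L$
$$\|\psi_T^*|_E\|\le\tfrac14m(\psi_T^*|_F),\qquad J\,m(\psi_T^*|_F)\ge4e^{\lambda T},\qquad\text{where }J(x)=\frac{w_+(x_T)^2}{w_+(x)^2}.$$

The space $H=T_zW\cap N_z$ has dimension $\dim F-1$, and $H\cap E(z)=0$ by Lemma 2.1(b). Choose $\omega\in N_z\setminus(E(z)\oplus H)$.

In a chart centered at $z_{t_0}$, let $Z_\delta(y)=\delta^{-1}\varphi(y/\delta)\,Df_{t_0}\omega$, where $\varphi\ge0$ is a smooth bump function supported in the unit ball. The first-order effect of adding $Z_\delta$ to $X$ on the rescaled holonomy is
$$\zeta_\delta(x)=\frac1{|X(x_T)|}\,\pi\int_0^TDf_{T-t}\,Z_\delta(x_t)\,dt .$$
An orbit segment of duration $T$ spends time $O(\delta)$ in the support of $Z_\delta$. Hence $|\zeta_\delta|\le K_0$, with $K_0$ independent of $x$ and of small $\delta$. After normalizing $\varphi$, we also have $\zeta_\delta(z)\to\psi_T^*\omega$ as $\delta\to0$.

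Since $(H\oplus\mathbb R\omega)\cap E(z)=0$, there are $c>0$ and $\kappa\ge1$ with the following property. For all small $\delta$, all $v\in H$ and all $s\in\mathbb R$, the vector $v'=\psi_T^*v+s\zeta_\delta(z)$ satisfies
$$|v'^F|\ge2c(|v|+|s|),\qquad |v'^E|\le\tfrac\kappa2|v'^F|. \tag{1}$$

By the choice of $T$, there is $\varepsilon>0$ such that, over $\hat L$, the conditions $|v^E|\le\kappa|v^F|$ and $|v'-\psi^*_Tv|\le2\varepsilon|v|$ imply
$$|v'^E|\le\tfrac\kappa2|v'^F|,\qquad J|v'^F|\ge2e^{\lambda T}|v^F|. \tag{2}$$

Let $K_1$ bound the projection $v\mapsto v^F$ near $\hat L$, and put $c_1=c\,w_+(z_T)^2/(2K_1\max w_+^2)$. Choose an integer $R\ge2$ with
$$\varepsilon c_1e^{\lambda(R-1)T}\ge4K_0 .$$

None of these constants depends on $\delta$. The orbit of $z$ is not periodic, so we can now fix $\delta$ such that the support of $Z_\delta$ misses both $V$ and $\{z_t:T\le t\le RT\}$. Put $X_a=X+aZ_\delta$, with flow $f^a_t$.

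**Step 2: the itinerary determines the parameter.**

*Claim. There are $\rho,a_0>0$ and neighborhoods $B$ of $z$ and $Q$ of $\hat L$ with the following property. Let $|a|,|a'|\le a_0$ and $x,y\in B\cap W$. Suppose that during $[0,nT]$, $n\ge1$, the lifted $X_a$-orbit of $x$ stays in $Q$ and stays $\rho$-close to the lifted $X_{a'}$-orbit of $y$. Then*
$$|a'-a|\le c_1^{-1}e^{-\lambda(n-1)T}.$$

Closeness in $\mathbb H$ means that the two velocity vectors agree up to a factor $2^j$ and a relative error $O(\rho)$. The integer $j$ is locally constant in time, and it is zero at time $0$ if $B$ is small. Near a singularity, $X_a=X_{a'}=X$, and $x\mapsto X(x)$ is bi-Lipschitz in a chart. Consequently
$$d(f^a_tx,f_t^{a'}y)=O(\rho)\,|X_a(f^a_tx)|\qquad(0\le t\le nT).$$

Put $x^k=f^a_{kT}x$. Project $f^{a'}_{kT}y$ along its orbit to the $X_a$-normal disc at $x^k$, and let $v_k$ be its rescaled coordinate. Then $|v_k|=O(\rho)$, and
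$$v_{k+1}=A_kv_k+(a'-a)\zeta_k+o(|v_k|+|a'-a|). \tag{3}$$
Here $A_k$ and $\zeta_k$ are $\psi_T^*$ and $\zeta_\delta$, computed for $X_a$ at $x^k$. In particular $|\zeta_k|\le2K_0$ for small $a_0$.

The remainder in (3) is uniform as $\rho,a_0\to0$. For segments that stay away from the support of $Z_\delta$, this is (P). The other segments lie in a fixed compact set of regular points, where the holonomy is uniformly $C^1$ in the point and the parameter.

As $B$ shrinks, the direction of $v_0$ approaches $H$, because $x,y\in W$ and $W$ is $C^1$ and locally invariant. So for small $B,\rho,a_0$, (1) and (3) give
$$|v_1^F|\ge c|a'-a|,\qquad |v_1^E|\le\kappa|v_1^F|.$$
We prove by induction on $k\ge1$ that
$$|v_k^E|\le\kappa|v_k^F|,\qquad w_+(x^k)^2|v_k^F|\ge e^{\lambda(k-1)T}w_+(x^1)^2|v_1^F|. \tag{4}$$
Assume (4) for $k$. Then
$$|v_k|\ge c_1e^{\lambda(k-1)T}|a'-a|. \tag{5}$$

By (5), the remainder in (3) is at most $\frac\varepsilon2|v_k|$. If $k<R$, then $\zeta_k=0$, since for small $B$ and $a_0$ the segment misses the support of $Z_\delta$. If $k\ge R$, then $|(a'-a)\zeta_k|\le\frac\varepsilon2|v_k|$ by (5) and the choice of $R$. In both cases $|v_{k+1}-A_kv_k|\le\varepsilon|v_k|$.

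By continuity, for small $Q$ and $a_0$, implication (2) holds for $X_a$ over $Q$ with all its factors of $2$ removed. This gives (4) for $k+1$. Finally $|v_n|\le1$, so (5) proves the Claim.

**Step 3: counting.** By Lemma 2.2, there is a multiple $\tau$ of $T$ such that $\hat L$ is covered by at most $e^{h\tau}$ open $(\tau,\rho/4)$-Bowen balls of the flow on $\mathbb H$. Shrink $Q$ into their union. Shrink $a_0$ so that the lifted flows of $X_a$ and $X$ are $\rho/4$-close up to time $\tau$.

The point $z$ shows that $X\in\mathcal F(V,B,Q)$. By our choice of $X$, it is an interior point of this set. Shrinking $a_0$ again, we have $X_a\in\mathcal F(V,B,Q)$ for all $|a|\le a_0$.

These fields do not vanish on $B$, and they equal $X$ on $V$. So for each $a$ there is $x(a)\in B\cap W$ whose lifted forward $X_a$-orbit stays in $Q$. Record a Bowen ball containing this lifted orbit at each of the times $0,\tau,\dots,(n-1)\tau$.

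There are at most $e^{hn\tau}$ possible records. Two orbits with the same record are $\rho$-close during $[0,n\tau]$. The Claim therefore gives
$$2a_0\le c_1^{-1}e^{\lambda T}e^{(h-\lambda)n\tau}\qquad\text{for all }n.$$
This is impossible, since $h<\lambda$. ∎

## 4. Periodic orbits near a class

This section needs no genericity.

**Proposition 4.1.** *Let $X\in\mathcal M^1$ and let $C$ be a non-trivial class. Suppose periodic orbits $\gamma_n$ converge in the Hausdorff metric to $L\subset C$, and $L$ carries a regular ergodic measure. Then $\gamma_n\subset C$ for infinitely many $n$.*

*Proof.* After dropping finitely many terms, $\Lambda=C\cup\bigcup_n\gamma_n$ is multi-singular hyperbolic. We show that, along a subsequence, some orbit goes from $\gamma_n$ to $C$. Applying this to $-X$ and that subsequence gives orbits from $C$ to $\gamma_n$, and the proposition follows.

*Case 1: $L\cap S_+=\emptyset$.* Then $w_+$ is bounded below on the $\gamma_n$. By Lemma 2.3, their points have unstable discs of uniform rescaled size.

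The function $\log w_-\circ f_T-\log w_-$ is bounded. By Birkhoff's theorem and recurrence, $\frac1k\log w_-(q_{kT})\to0$ for almost every point $q$ of the regular measure. Such a point $q\in L$ has a stable disc.

Take $q^n\in\gamma_n$ with $q^n\to q$. Project the unstable disc of $q^n$ along the flow to the normal disc at $q$. The result contains a graph of small slope over a fixed ball in $F(q)$, and it passes arbitrarily close to $0$. For large $n$ it meets the stable disc of $q$, as required.

*Case 2: $L\cap S_+\ne\emptyset$.* Then $m_n=\min_{\gamma_n}w_+\to0$. Along a subsequence, the minimum is attained at points $y^n\to\sigma\in S_+$, and $m_n=|X(y^n)|$.

Fix $|\lambda^c|<\mu_1<\mu_2<\lambda^{uu}$ and a small closed ball $B$ around $\sigma$. Follow $y^n$ backward until it reaches $\partial B$, at $x^n=f_{-t_n}(y^n)$. Then $t_n\to\infty$, and we may assume $x^n\to x\in W^s_{\rm loc}(\sigma)\cap L$.

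By Lemma 2.1(a), the flow direction on $B\cap\Lambda$ is close to $E^{cu}$. Hence
$$m_n\ge K^{-1}e^{-\mu_1t_n}.$$
Choose $C^1$ coordinates in which $W^s_{\rm loc}(\sigma)=\{u=0\}$, with $u\in E^{uu}$. Invariance of this manifold gives $u\circ f_1=(e^{A}|_{E^{uu}}+o(1))\,u$ near $\sigma$. For small $B$ it follows that
$$|u(x^n)|\le Ke^{-\mu_2t_n}|u(y^n)|\le K'e^{-\mu_2t_n}m_n=o(m_n^2).$$

On the other hand, $w_+\ge m_n$ on all of $\gamma_n$. For each small $\alpha$, Lemma 2.3 gives an $\alpha$-Lipschitz unstable disc at $x^n$ of radius at least $c_\alpha m_n^2$, with $c_\alpha>0$ independent of $n$.

By Lemma 2.1(b), $Du|_{F(x)}$ is an isomorphism. Fix $\alpha$ small in terms of this isomorphism. For large $n$, the restriction of $u$ to the disc is then a Lipschitz-small perturbation of a uniformly invertible affine map, and its value at the center is $o(m_n^2)$. So it has a zero. Thus $W^u(\gamma_n)$ meets $W^s(\sigma)$. ∎

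## 5. Proof of Theorem 3

We extend the passage near each singularity artificially, so that every fine pseudo-orbit can be shadowed. We then remove the artificial passages, using one parameter for each singularity.

Let $S=S_+\cup S_-$. The parameter space $\mathbb R^S$ carries the sup norm. Constants are chosen in the order
$$\theta,\ \varrho,\ T,\ \delta,\ T',\ \varepsilon_1,\ \varepsilon,$$
where $T,T'$ are large and the others are small. The implied constants in $O(\theta)$ do not depend on the later choices. We describe the local constructions at $\sigma\in S_+$. At $\sigma\in S_-$ they are applied to $-X$.

**Step 1: passages.** Take linearizing coordinates $(s,c,u)\in E^{ss}\oplus E^c\oplus E^{uu}$. Choose Euclidean norms and $\mu>|\lambda^c|$ such that $e^{tA}|_{E^{ss}}$ and $e^{-tA}|_{E^{uu}}$ have norm at most $e^{-\mu t}$ for $t\ge0$. We may assume that the Riemannian metric is Euclidean in these charts.

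Consider the box $B_\sigma=\{|s|,|c|,|u|\le\varrho\}$. Take $\varrho$ so small that the doubled boxes miss $p$ in case (i), and miss $\gamma\cup\gamma'$ in case (ii). By Lemma 2.1(a), we may also assume $|s|\le\varrho/2$ on $C\cap B_\sigma$. So orbits of $C$ enter the box through $\{|c|=\varrho\}$ and leave it through $\{|u|=\varrho\}$. The angles between these faces and $X$ are bounded below independently of $\varrho$.

Consider a crossing that enters at $c=\nu\varrho$, where $\nu=\pm1$ is its *side*. Call its exit coordinate $c$ its *height*. Then $\nu c>0$, and the crossing takes time $\tau(c)=|\lambda^c|^{-1}\log(\varrho/|c|)$. For $\nu c>0$ put
$$G^s(c)=e^{\tau(c)A}|_{E^{ss}},\qquad G^u(c)=e^{-\tau(c)A}|_{E^{uu}},$$
and for $\nu c\le0$ put $G^s(c)=0$ and $G^u(c)=0$. Since $\mu>|\lambda^c|$, both functions are $C^1$, with derivative zero at $c=0$.

Let $\beta$ be a smooth bump function supported in $[-\delta,\delta]$ and equal to $1$ on $[-\delta/2,\delta/2]$. By modifying $X$ in a flow box inside each $B_\sigma$, shortly before the exit face, we obtain a smooth family $X_a$ with $X_0=X$. Its effect is to compose the crossing map with
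$$(s,c,u)\mapsto\big(s,\ c+a_\sigma\beta(c)\beta(|s|),\ u\big).$$

Define the *passage* with side $\nu$ as the set of triples (entry, exit, parameter)
$$\Big(\big(s,\ \nu\varrho,\ G^u(c)u\big),\ \ \big(G^s(c)s,\ c+a_\sigma\beta(c),\ u\big),\ \ a\Big), \tag{6}$$
where $|s|<\varrho$, $|c|<3\delta$, $|u|=\varrho$ and $a$ is small. We still call $c$ the height.

A point of the passage is *genuine* if $\nu c>0$. For small $\delta$ we have $|G^s(c)s|<\delta/2$, so genuine points correspond to orbit segments of $X_a$.

The *cut passage* is defined by (6) with $G^s$ and $G^u$ replaced by $0$ for all $c$. It agrees with the passage where $\nu c\le0$. In a cut passage, the entry and the exit are independent of each other.

**Step 2: itineraries.** A *node* is a point $p_j\in C$ outside the interiors of the boxes, together with a section $\Sigma_j$ through it. The section is an entry face, an exit face, or the normal disc at $p_j$. Let $E_j,F_j\subset T_{p_j}\Sigma_j$ be the projections of $E,F$ along $X$.

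An *$\varepsilon$-itinerary* is a cyclic or bi-infinite sequence of nodes, together with *links* $R_j\subset\Sigma_j\times\Sigma_{j+1}\times\mathbb R^S$. Each link is of one of two kinds, and only finitely many are of the first kind.

* A passage or cut passage containing a point that is $\varepsilon$-close to $(p_j,p_{j+1},0)$ and has height in $[-2\delta,2\delta]$.
* A *regular link*. This is the product of $\mathbb R^S$ with the graph of the $X$-holonomy along an orbit segment of duration $t\le T'$. The segment starts at $p_j$, ends $\varepsilon$-close to $p_{j+1}$, has no crossing with $|c|\le\frac32\delta$, and satisfies
$$\|\psi_t|_E\|\le\theta,\qquad m(\psi_t|_F)\ge\theta^{-1}. \tag{7}$$

Regular links avoid the support of $X_a-X$, so they are also holonomies of $X_a$.

*For every $\varepsilon$ there is an $\varepsilon$-itinerary without cut passages, in which the reference point of each passage has $\nu c\ge0$. In case (i) it is cyclic, and a marked regular link passes $\varepsilon$-close to $p$. In case (ii) it follows $\gamma$ in the far past and $\gamma'$ in the far future.*

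To see this, take a very fine pseudo-orbit inside $C$, periodic through $p$ or going from $\gamma$ to $\gamma'$. Consider each stay in a doubled box that meets $B_\sigma$, and fix a large threshold for its duration.

* If the stay is shorter than the threshold, replace it by a true orbit segment of $C$.
* If it is longer, it begins near $C\cap W^s_{\rm loc}(\sigma)$ and ends near $C\cap W^u_{\rm loc}(\sigma)$. Replace it by orbit segments in these two sets, joined by a passage of height $0$.

The new jumps are arbitrarily small if the threshold is large and the pseudo-orbit is fine enough. Now declare all crossings with $|c|\le2\delta$ to be passages. It remains to divide the stretches between passages into regular links.

By Lemma 2.1(c), we can choose $T$ so that (7) holds, with room to spare, for all segments in $C$ of duration at least $T$ with endpoints outside the interiors of the boxes. Crossings with $|c|>2\delta$ have bounded duration. So for a suitable $T'$, any stretch of duration at least $T$ can be divided, outside the boxes, into pieces of duration in $[T,T']$. Each piece is close to a true orbit segment of $C$, which gives a regular link. (A cycle without passages may be repeated to make it long.)

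For small $\delta$, a stretch of duration less than $T$ between two passages is close to a connection from some $\sigma$ to some $\sigma'$. The Kupka–Smale property requires $\dim W^u(\sigma)+\dim W^s(\sigma')>\dim M$. This forces $\sigma\in S_-$ and $\sigma'\in S_+$. For such a segment, $|X|$ is comparable to $\varrho$ at both ends, and Lemma 2.1(c) bounds $\|\psi_t|_E\|$ and $m(\psi_t|_F)^{-1}$ by $O(\varrho^2)$. So (7) holds here as well, for small $\varrho$.

**Step 3: shadowing.** Near $(p_j,p_{j+1},0)$, each link is a $C^1$ manifold whose tangent spaces are $O(\theta)$-close to $E_j\times F_{j+1}\times\mathbb R^S$. For regular links this follows from (7).

For passages and cut passages, use as coordinates $a$, the $s$-coordinate of the entry, and the $(c,u)$-coordinates of the exit. By (6), the remaining coordinates have small derivatives when $\delta$ is small and $|a|\,\|\beta'\|_\infty\le\frac12$. By Lemma 2.1(a), for small $\varrho$, the space $E_j$ is close to $E^{ss}$ and $F_{j+1}$ is close to $E^{cu}\cap T\Sigma_{j+1}$. This proves the assertion.

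Take coordinates $(\xi_j,\eta_j)\in E_j\oplus F_j$ on $\Sigma_j$, centered at $p_j$. The links belong to a compact family of $C^1$ manifolds. So there is a uniform $\varepsilon_1$ such that, on balls of radius $\varepsilon_1$, each link is a graph
$$(\eta_j,\xi_{j+1})=\Gamma_j(\xi_j,\eta_{j+1},a),\qquad \operatorname{Lip}\Gamma_j=O(\theta),\quad |\Gamma_j(0)|=O(\varepsilon). \tag{8}$$

For $\varepsilon\ll\varepsilon_1$ and $|a|\le\varepsilon_1$, the system (8) is a fixed-point equation for a contraction of the product of these balls, in the sup norm. It has a unique *solution* $z_j(a)\in\Sigma_j$. If $\theta$ was chosen small enough, then
$$d(z_j(0),p_j)=O(\varepsilon),\qquad d(z_j(a),z_j(a'))\le\tfrac12|a-a'|. \tag{9}$$

Consider a passage or cut passage at $\sigma$ whose height $c_j(a)$ along the solution lies in $(-\delta/2,\delta/2)$. By (6), $c_j(a)+a_\sigma$ is the $c$-coordinate of a point of the solution. Hence
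$$c_j(a)=-a_\sigma+\big(\text{a }\tfrac12\text{-Lipschitz function of }a\big). \tag{10}$$

The Lipschitz inverse function theorem now gives the following. *Small heights of passages at pairwise distinct singularities can be moved along any prescribed short path, by moving $a$ along a path at most twice as long.*

**Step 4: removing artificial passages.** Start with the itinerary of Step 2 and its solution at $a=0$. By (9), every non-genuine passage has height $O(\varepsilon)$. We alternate two operations.

*Reduction.* Replace every non-genuine passage by the corresponding cut passage. Then, as long as two cut passages belong to the same singularity, delete everything between them. Merge them into one cut passage, with the entry of the first and the exit of the second. In the cyclic case, delete the arc that does not contain the marked link.

The remaining points $z_j$ still form a solution, because the entry and exit of a cut passage are independent. The height of a merged passage is one of the two old heights. After a reduction, the cut passages belong to distinct singularities. Let $D$ be the largest absolute value of their heights, or $0$ if there are none. After the first reduction, $D=D_0=O(\varepsilon)$.

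*Motion.* Using (10), move $a$ so that the heights of all cut passages are multiplied by $1-t$, with $t$ increasing from $0$. Stop when $t=1$, or when a genuine passage first reaches height $0$. Then reduce again.

These later reductions do not increase $D$, because newly cut passages have height $0$. During a motion, $a$ travels at most twice the decrease of $D$. So the whole parameter path has length at most $2D_0$. By (9), the surviving points stay $O(\varepsilon)$-close to their original nodes. Thus every itinerary that occurs is an $O(\varepsilon)$-itinerary, with a constant independent of the number of operations, and Step 3 applies throughout.

Each early stop decreases the finite number of genuine passages, so the process ends. At the end, the cut passages have height $0$ and belong to distinct singularities, and all other passages are genuine.

Now replace each cut passage by the uncut passage with the same side $\nu_j$. Since its height is $0$, the solution does not change. Use (10) once more to move these heights to $\nu_j\varepsilon'$, where $\varepsilon'>0$ is so small that the other passages remain genuine.

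Every link is now an orbit segment of $X_a$, with $|a|=O(\varepsilon)$. The family $X_a$ was fixed before $\varepsilon$, so $X_a\to X$ in $C^\infty$ as $\varepsilon\to0$.

In case (i) we obtain a periodic orbit passing near $p$. In case (ii) we obtain an orbit that stays near $\gamma$ in the far past and near $\gamma'$ in the far future, so it lies in $W^u(\gamma)\cap W^s(\gamma')$. A vector of a section tangent to both manifolds gives a bounded solution of the linearization of (8) at fixed $a$. That linearization is a contraction, so the vector is zero. In the section the two manifolds have the complementary dimensions $\dim F$ and $\dim E$. The intersection is therefore transverse. ∎

## 6. Proofs of Theorem 1 and Corollary 4

We use two standard facts. First, the chain relation is upper semicontinuous in the vector field. Second, a uniformly hyperbolic class contains a periodic orbit. In particular, every class of every $X\in\mathcal M^r$ contains a hyperbolic *critical element*, that is, a singularity or a periodic orbit.

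**Finiteness.** Let $X$ satisfy Theorem 2, and suppose it has infinitely many classes. Only finitely many contain singularities, so there are periodic orbits $\gamma_n$ in pairwise distinct classes. We may assume that they converge to a chain transitive set $L$ inside a class $C$, and that none of them lies in $C$.

Hyperbolic critical elements are locally maximal. Hence $C$ is non-trivial and $L$ is not a single singularity.

If $L$ contains a singularity, that singularity is active in $L$, and Theorem 2 gives $h_{\rm top}(L)>0$. If $L$ contains none, all its ergodic measures are regular. In both cases $L$ carries a regular ergodic measure, which contradicts Proposition 4.1.

So $X$ has finitely many classes. Each class is then isolated: an orbit staying near it has both limit sets in it, and so belongs to it.

**Density of periodic orbits.** The fields satisfying the hypotheses of Theorem 3 are dense in $\mathcal M^r$. This follows from smoothing, the Kupka–Smale theorem, and Sternberg's linearization theorem for non-resonant singularities.

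For basic open sets with $\overline{O'}\subset O$, consider two conditions on $Y$:

* the chain recurrent set of $Y$ misses $\overline{O'}$;
* a critical element of $Y$ meets $O$.

Both are open, and their union is dense by Theorem 3(i). So, generically, critical elements are dense in the chain recurrent set. A non-trivial class is connected and contains finitely many singularities. Together with finiteness, this shows that periodic orbits are dense in each non-trivial class.

**Homoclinic relations.** By separability, countably many local continuations $Y\mapsto(\gamma_Y,\gamma'_Y)$ account for all ordered pairs of distinct periodic orbits of all fields in $\mathcal M^r$. On the domain of each continuation, consider two conditions:

* $\gamma_Y$ and $\gamma'_Y$ lie in different classes;
* $W^u(\gamma_Y)$ and $W^s(\gamma'_Y)$ have a transverse intersection.

Both are open, and their union is dense by Theorem 3(ii). So, generically, any two periodic orbits in one class are homoclinically related. With the density just proved, each non-trivial class is a homoclinic class. This proves Theorem 1(a).

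**Openness.** Let $n(Y)$ be the number of classes of $Y$. Hyperbolic critical elements in distinct classes stay in distinct classes under perturbation. So each set $\{n\ge k\}$ is open.

A generic $X$ has $n(X)<\infty$ and lies on the boundary of none of these sets. Hence $n$ is constant near $X$, and every nearby $Y$ has exactly one class $C_i(Y)$ near each class $C_i$ of $X$. If $C_i$ is trivial, so is $C_i(Y)$. Otherwise $C_i$ contains a transverse homoclinic orbit, which persists and gives a horseshoe in $C_i(Y)$. The union of these neighborhoods proves Theorem 1(b). ∎

**Proof of Corollary 4.** We use three results of [PYY2], whose main theorems we letter in order of appearance.

* *Theorem F.* The entropy of an isolated multi-singular hyperbolic set of positive entropy varies continuously with the field in the $C^1$ topology.
* *Theorem G.* Let $C$ be an isolated multi-singular hyperbolic class with active, non-degenerate singularities. Suppose $C$ contains periodic orbits and they are all homoclinically related. Then every Hölder potential with $\phi(\sigma)<P(\phi,X|_C)$ at the singularities of $C$ has a unique equilibrium state on $C$.
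* *Theorem H.* Let $X$ be $C^1$-generic and let $C$ be a non-trivial isolated multi-singular hyperbolic class. For all $Y$ near $X$, the maximal invariant set of $Y$ near $C$ has a unique measure of maximal entropy.

Theorem 1(a) supplies the hypotheses of Theorem G, which gives the first assertion of (a). Non-trivial classes have positive entropy, so this includes $\phi=0$.

On the open and dense set of Theorem 1(b), consider the condition that the non-trivial classes have pairwise distinct entropies. It is open by Theorem F. It is dense, because multiplying the field by a smooth function equal to $1+\epsilon_i$ near $C_i$ multiplies the entropy of $C_i$ by $1+\epsilon_i$. Under this condition, if the entropy of $X$ is positive, exactly one class attains it. This completes (a).

For (b), take $X\in\mathcal M^1$ generic for both Theorem 1 and Theorem H. Intersect the neighborhood found in the proof of Theorem 1(b) with the finitely many neighborhoods given by Theorem H. In this intersection every class has exactly one measure of maximal entropy. The union of these neighborhoods is open and dense in $\mathcal M^1$, and hence among star fields. ∎
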